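\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mc}{\mathcal}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\title{Filling families on $\omega_1$ and Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show in ZFC that for every $\eps>0$ there is a compact hereditary family of finite subsets of $\om_1$ such that every finite $A\subseteq\om_1$ has a subset in the family of size at least $(1-\eps)|A|$. This answers Problem DU of Argyros and Fremlin in the negative. The same family works for all non-decreasing weights at once. Passing from families to submeasures and norms, we prove that a weight on a set of size at most $\aleph_1$ can be filled by a compact family iff its summable ideal is nowhere tall. We also obtain a $c_0$-saturated space with a weakly null unconditional basis of length $\om_1$ all of whose arithmetic means have norm at least $1-\eps$.
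\end{abstract}

\maketitle

\section{Introduction}

A hereditary family $\mc F$ of finite subsets of a set $\Gamma$ is \emph{$c$-filling} if every finite $A\subseteq\Gamma$ has a subset $F\in\mc F$ with $|F|\geq c|A|$. It is \emph{compact} if no infinite set has all its finite subsets in $\mc F$. On $\om$, the Schreier family is both compact and $1/2$-filling. Whether there is such a family on $\om_1$ is a question attributed to Argyros and recorded by Fremlin as \emph{Problem DU} (see \cite{Fre} and \cite{DP}). Fremlin also asked whether, under $\mathrm{MA}+\neg\mathrm{CH}$, every $1/2$-filling family on $\om_1$ must contain all finite subsets of some uncountable set.

Several partial answers are known. There are no compact filling families on real-valued measurable cardinals (\cite{Fre}). Apter and D\v zamonja (\cite{AD}) excluded them on Ramsey cardinals, and on $\om_1$ in certain models without choice. Dodos and Kanellopoulos (\cite{DK}) proved that an analytic filling family on the Cantor set is never compact. In the other direction, if $\mathrm{cov}(\mc N)=\aleph_1$, then some filling family on $\om_1$ does not contain all finite subsets of any \emph{uncountable} set (see \cite{Fre}, \cite{DP}). Compact families with weaker largeness properties exist in ZFC. Avil\'es, Plebanek, and Rodr\'iguez (\cite{APR}) constructed one which is filling in a measure-theoretic sense. Lopez-Abad and Todorcevic (\cite{LT}, see also \cite{AM}) constructed, on every cardinal below the first $\om$-Erd\H os cardinal, one which has arbitrarily large members inside every infinite set. To our knowledge, no compact filling family on an uncountable set was known, even consistently.

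In \cite{BF} Borodulin-Nadzieja and Farkas studied a family $\mc F$ on $\om$ through the norm $\Phi_{\mc F}$ it generates, and through the submeasures $\varphi_{\mc F,\tau}$ obtained by evaluating this norm along a weight $\tau$. In this language, to be filling means that $\varphi_{\mc F,\tau}$ is equivalent to the measure given by $\tau$. They did not treat Problem DU itself, but they used this translation to settle a weighted variant on $\om$: no compact family fills a weight whose summable ideal is proper and tall. So a decaying weight is an obstruction, and Problem DU asks whether uncountability is another one.

\medskip
In this article we show that it is not. For sets of size at most $\aleph_1$, the obstruction found in \cite{BF} is the only one. The necessary background is collected in Sections \ref{families} and \ref{spaces}.

Section \ref{main} contains the main result, Theorem \ref{DU}. For every $\eps>0$ there is a compact family $\mc F$ on $\om_1$ such that every finite $A$ has a subset in $\mc F$ which contains a $(1-\eps)$-portion of \emph{every final segment} of $A$. In particular, both questions above have a negative answer in ZFC. Moreover, $\mc F$ fills every non-decreasing weight, whereas by \cite{BF} no compact family fills all non-increasing ones.

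The construction starts from a standard tool, a coherent system of finite sets of the kind given by Todorcevic's function $\rho$ (\cite{Tod}). We then delete points from $A$ twice. The first deletion imitates the Schreier family. The second one is the new step. It keeps only those points whose neighbourhood in $A$ cannot grow upwards for long without acquiring a new minimum. A double counting argument, in the spirit of the mass transport principle (see \cite{BLPS}), shows that few points are lost, and compactness follows because ordinals cannot decrease forever.

In Section \ref{applications} we return to ideals and norms. We prove that for a weight $\tau$ on a set of size at most $\aleph_1$ the following are equivalent: (i) the summable ideal of $\tau$ is nowhere tall; (ii) $\tau$ is filled by a compact family; (iii) Mazur's Lemma fails for averages taken with respect to $\tau$. We also present a $c_0$-saturated space and a reflexive space witnessing (iii) for the constant weight on $\om_1$.

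In Section \ref{larger} we observe that the version of Problem DU for the continuum is independent of ZFC, and we state what remains open for larger cardinals.

\section{Basics of families and submeasures}\label{families}

An ordinal is identified with the set of its predecessors, so $A\setminus\xi=\{\al\in A\colon \al\geq\xi\}$ for a set $A$ of ordinals. From now on, a \emph{family on $\Gamma$} is a set $\mc F\subseteq[\Gamma]^{<\om}$ which is closed under taking subsets and contains $\emptyset$ and all singletons. A set $X\subseteq\Gamma$ is \emph{homogeneous} for $\mc F$ if $[X]^{<\om}\subseteq\mc F$. The homogeneous sets form the closure of $\mc F$ in $2^\Gamma$. Hence $\mc F$ is compact in $2^\Gamma$ iff it has no infinite homogeneous set, in agreement with the terminology above.

A \emph{weight} on $\Gamma$ is a function $\tau\colon\Gamma\to(0,\infty)$. As in \cite{BF}, we associate with $\tau$ and $\mc F$ a measure, a submeasure, and a (possibly improper) \emph{summable ideal}:
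\begin{gather*}
\mu_\tau(A)=\sum_{\ga\in A}\tau_\ga,\qquad
\varphi_{\mc F,\tau}(A)=\sup\big\{\mu_\tau(A\cap F)\colon F\in\mc F\big\},\\
\mc I_\tau=\big\{A\subseteq\Gamma\colon\mu_\tau(A)<\infty\big\}.
\end{gather*}
We say that $\mc F$ is \emph{$c$-filling for $\tau$} if $\varphi_{\mc F,\tau}(A)\geq c\,\mu_\tau(A)$ for every finite $A\subseteq\Gamma$. For the constant weight this is the notion from the Introduction.

\begin{exa}
The \emph{Schreier family} $\{F\subseteq\om\colon |F|\leq\min F+1\}\cup\{\emptyset\}$ is compact. It is $1/2$-filling, because it contains the set of the $\lceil |A|/2\rceil$ largest elements of each finite $A$.
\end{exa}

\begin{exa}\label{summable}
Let $\tau$ be a weight on $\om$ with $\mu_\tau(\om)<\infty$, and let $\eps>0$. Choose an increasing $g\colon\om\to\om$ such that $g(m)>m$ and $\mu_\tau(\om\setminus g(m))\leq\eps\tau_m$ for every $m$. Then $\{F\subseteq\om\colon F\subseteq g(\min F)\}\cup\{\emptyset\}$ is a compact family. It is $(1-\eps)$-filling for $\tau$, because passing from $A$ to $A\cap g(\min A)$ loses at most $\eps\tau_{\min A}\leq\eps\mu_\tau(A)$.
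\end{exa}

The ideal $\mc I_\tau$ is \emph{tall on $X$} if every infinite subset of $X$ has an infinite subset in $\mc I_\tau$. It is \emph{nowhere tall} if it is not tall on any $X\notin\mc I_\tau$.

\begin{fact}\label{nowhere}
For a weight $\tau$ on $\Gamma$ the following are equivalent: (i) $\mc I_\tau$ is nowhere tall; (ii) there is no injective sequence $(\ga_n)$ in $\Gamma$ with $\tau_{\ga_n}\to0$ and $\sum_n\tau_{\ga_n}=\infty$; (iii) $\{\ga\colon\tau_\ga<\de\}\in\mc I_\tau$ for some $\de>0$.
\end{fact}
\begin{proof}
(i)$\to$(ii): The ideal would be tall on the range of such a sequence.

(ii)$\to$(iii): If (iii) fails, choose pairwise disjoint finite sets $A_k\subseteq\{\ga\colon\tau_\ga<2^{-k}\}$ with $\mu_\tau(A_k)\geq1$, and enumerate their union.

(iii)$\to$(i): If $X\notin\mc I_\tau$, then $\{\ga\in X\colon\tau_\ga\geq\de\}$ is infinite and has no infinite subset in $\mc I_\tau$.
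\end{proof}

\begin{thm}[{\cite[Theorem 7.2]{BF}}]\label{BFfilling}
Let $\tau$ be a weight on $\om$ such that $\tau_n\to0$ and $\sum_n\tau_n=\infty$, and let $c>0$. Then no compact family on $\om$ is $c$-filling for $\tau$.
\end{thm}

\section{Basics of Banach spaces}\label{spaces}

All Banach spaces are real. For a family $\mc F$ on $\Gamma$ and a finitely supported $x\in\mathbb R^\Gamma$ let
\[ \Phi_{\mc F}(x)=\sup\bigg\{\sum_{\ga\in F}|x_\ga|\colon F\in\mc F\bigg\}. \]
The completion under this norm is denoted by $X_{\mc F}$ (see \cite{BF} for countable $\Gamma$ and \cite{BMR} for uncountable $\Gamma$). The unit vectors $(e_\ga)$ form a normalized $1$-unconditional basis of $X_{\mc F}$. The norm and the submeasure are linked by
\begin{equation}\label{link}
\varphi_{\mc F,\tau}(A)=\Phi_{\mc F}\bigg(\sum_{\ga\in A}\tau_\ga e_\ga\bigg)\qquad\text{for finite }A\subseteq\Gamma.
\end{equation}

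A space is \emph{$c_0$-saturated} if each of its infinite dimensional closed subspaces contains a copy of $c_0$. An indexed set $(x_\ga)_{\ga\in\Gamma}$ of vectors is \emph{weakly null} if $\{\ga\colon|x^*(x_\ga)|\geq\eta\}$ is finite for every functional $x^*$ and every $\eta>0$.

\begin{fact}\label{saturated}
If $\mc F$ is compact, then $X_{\mc F}$ is $c_0$-saturated and $(e_\ga)$ is weakly null.
\end{fact}
\begin{proof}
For countable $\Gamma$, saturation is part of \cite[Theorem 6.3]{BF}. In general, a separable subspace lies in the closed span of $(e_\ga)_{\ga\in S}$ for some countable $S$, and this span is $X_{\mc F\cap[S]^{<\om}}$. If $|x^*(e_\ga)|\geq\eta$ for infinitely many $\ga$, then by unconditionality countably many of these vectors span $\ell_1$, which contradicts saturation.
\end{proof}

We will also use the following two results. The first is the weighted form of Mazur's Lemma which is derived from Theorem \ref{BFfilling} in \cite{BF}.

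\begin{thm}[{\cite[Corollary 7.6]{BF}}]\label{BFmazur}
Let $(x_n)$ be a bounded weakly null sequence in a Banach space, and let $\tau$ be as in Theorem \ref{BFfilling}. For every $c>0$ there is a nonempty finite $A\subseteq\om$ such that $\|\sum_{n\in A}\tau_nx_n\|<c\,\mu_\tau(A)$.
\end{thm}

\begin{thm}[\cite{DFJP}]\label{interpolation}
If $W$ is a weakly compact subset of a Banach space $X$, then there are a reflexive space $Y$ and a bounded operator $j\colon Y\to X$ such that $W$ is contained in the image of the unit ball of $Y$.
\end{thm}

\section{A compact filling family on $\omega_1$}\label{main}

The next lemma is well known. It is a reformulation of the existence of a subadditive finite-to-one function on pairs of countable ordinals (see \cite[Chapter 3]{Tod}). We include a proof in order to have an explicit bound on the size of the sets.

\begin{lem}\label{coherent}
There are sets $H_n(\be)$, for $n\in\om$ and $\be<\om_1$, such that
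\begin{itemize}
\item[(H1)] $\be\in H_n(\be)\subseteq\be+1$ and $|H_n(\be)|\leq n+1$;
\item[(H2)] $H_n(\be)\subseteq H_{n+1}(\be)$ and $\bigcup_nH_n(\be)=\be+1$;
\item[(H3)] if $\al\in H_n(\be)$, then $H_n(\al)=H_n(\be)\cap(\al+1)$.
\end{itemize}
\end{lem}
\begin{proof}
We proceed by recursion on $\be$, maintaining in addition that $n-|H_n(\be)|\to\infty$. Let $H_n(0)=\{0\}$. For $\be>0$ fix $\be_0\leq\be_1\leq\cdots$ with $\bigcup_k(\be_k+1)=\be$. Choose $n_0<n_1<\cdots$ such that
\[ |H_n(\be_k)|\leq n-k\quad\text{and}\quad \be_0,\dots,\be_k\in H_n(\be_k)\qquad\text{whenever }n\geq n_k. \]
Put $H_n(\be)=\{\be\}$ for $n<n_0$, and $H_n(\be)=H_n(\be_k)\cup\{\be\}$ for $n_k\leq n<n_{k+1}$.

Conditions (H1) and (H3), and the additional requirement, follow at once from the inductive hypothesis. If $n\geq n_j$, then $\be_j\in H_n(\be)$, so $H_n(\be_j)\subseteq H_n(\be)$ by (H3). Together with (H2) for the ordinals $\be_j$, this gives (H2) for $\be$.
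\end{proof}

Fix such a system. For a finite $B\subseteq\om_1$ and $\al\in B$ define
\[ r^B_n(\al)=\min\big(B\cap H_n(\al)\big),\qquad C^B_n(\al)=\big\{\be\in B\colon r^B_n(\be)=r^B_n(\al)\big\}. \]
We call the sets $C^B_n(\al)$ the \emph{$n$-classes} of $B$. For each $n$ they partition $B$. The superscript is dropped when $B$ is clear from the context.

\begin{fact}\label{classes}
Let $B\subseteq\om_1$ be finite and $\al,\be\in B$.
\begin{itemize}
\item[(a)] If $\al\in H_n(\be)$, then $r_n(\al)=r_n(\be)$.
\item[(b)] $r_n(\al)=\min C_n(\al)$.
\item[(c)] If $n\leq m$, then $C_n(\al)\subseteq C_m(\al)$ and $r_n(\al)\geq r_m(\al)$.
\end{itemize}
\end{fact}
\begin{proof}
Part (a) follows from (H3). By (a) we have $r_n(\al)\in C_n(\al)$, and each $\be\in C_n(\al)$ satisfies $\be\geq r_n(\be)=r_n(\al)$. This proves (b). If $n\leq m$, then $r_n(\be)\in H_m(\be)$, so $r_m(\be)=r_m(r_n(\be))$ by (a). Thus $r_m$ is constant on $n$-classes, and (c) follows.
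\end{proof}

\begin{thm}\label{DU}
For every $\eps\in(0,1)$ there is a compact family $\mc F$ on $\om_1$ with the following property. Every finite $A\subseteq\om_1$ has a subset $F\in\mc F$ such that
\[ |F\setminus\xi|\geq(1-\eps)|A\setminus\xi|\qquad\text{for every }\xi<\om_1. \]
In particular, $\mc F$ is $(1-\eps)$-filling.
\end{thm}
\begin{proof}
Fix an integer $K\geq2/\eps$, and for $n\in\om$ let
\[ M_n=2^{n+1}K(n+1)\qquad\text{and}\qquad D_n=2^{n+1}KM_n. \]
For a finite $A\subseteq\om_1$ and $\al\in A$ put $U^A_n(\al)=\{\be\in A\colon\al\in H_n(\be)\}$. Call a finite set $B$ \emph{sparse} if $|U^B_n(\al)|\leq M_n$ for all $\al\in B$ and $n\in\om$. An $n$-class of $B$ with minimum $\ga$ is contained in $U^B_n(\ga)$. So the $n$-classes of a sparse set have at most $M_n$ elements.

\begin{claim}\label{first}
Every finite $A\subseteq\om_1$ has a sparse subset $B$ such that $|B\setminus\xi|\geq(1-1/K)|A\setminus\xi|$ for every $\xi$.
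\end{claim}
\begin{proof}[Proof of the claim]
Let $B$ consist of those $\al\in A$ for which $|U^A_n(\al)|\leq M_n$ for all $n$. Clearly $B$ is sparse. Fix $\xi$ and write $A'=A\setminus\xi$. If $\al\in A'$, then $U^A_n(\al)\subseteq A'$. Hence, by (H1),
\[ \sum_{\al\in A'}|U^A_n(\al)|\leq\sum_{\be\in A'}|H_n(\be)|\leq(n+1)|A'|. \]
Therefore at most $(n+1)|A'|/M_n=2^{-n-1}|A'|/K$ elements of $A'$ satisfy $|U^A_n(\al)|>M_n$. Summing over $n$, we get $|A'\setminus B|\leq|A'|/K$.
\end{proof}

Now let $B$ be sparse, $\al\in B$, and $n\in\om$. Denote by $W^B_n(\al)$ the set of all $m>n$ such that
\begin{itemize}
\item[(W1)] $r^B_m(\al)=r^B_n(\al)$, and
\item[(W2)] $C^B_m(\al)\setminus C^B_{m-1}(\al)$ contains an ordinal greater than $\al$.
\end{itemize}
These are the steps at which the class of $\al$ gains a point above $\al$ while its minimum is still the one it had at step $n$. Define
\[ B^\circ=\big\{\al\in B\colon |W^B_n(\al)|\leq D_n\text{ for every }n\big\}. \]

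\begin{claim}\label{second}
If $B$ is sparse, then $|B^\circ\setminus\xi|\geq(1-1/K)|B\setminus\xi|$ for every $\xi$.
\end{claim}
\begin{proof}[Proof of the claim]
Fix $\xi$ and $n$, and write $B'=B\setminus\xi$. Let $c_m$ be the number of $m$-classes of $B$ which meet $B'$. For an $n$-class $C$ meeting $B'$ put
\[ W(C)=\bigcup\big\{W_n(\al)\colon\al\in C\cap B'\big\}. \]

Fix $m>n$. Suppose that $m\in W(C)$, say $m\in W_n(\al)$ with $\al\in C\cap B'$. By (W2), the class $C_m(\al)$ contains at least two $(m-1)$-classes meeting $B'$: the class of $\al$, and the class of some ordinal greater than $\al$. By (W1), $\min C_m(\al)=\min C$, so different $n$-classes $C$ lead to different $m$-classes in this way. Every $m$-class meeting $B'$ contains at least one $(m-1)$-class meeting $B'$. Consequently,
\[ |\{C\colon m\in W(C)\}|\leq c_{m-1}-c_m. \]

Summing over $m>n$, we obtain $\sum_C|W(C)|\leq c_n\leq|B'|$. Each $C$ has at most $M_n$ elements, so
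\[ \sum_{\al\in B'}|W_n(\al)|\leq M_n|B'|. \]
Thus at most $M_n|B'|/D_n=2^{-n-1}|B'|/K$ elements of $B'$ satisfy $|W_n(\al)|>D_n$. Summing over $n$, we get $|B'\setminus B^\circ|\leq|B'|/K$.
\end{proof}

Let
\[ \mc F=\big\{F\colon F\subseteq B^\circ\text{ for some sparse }B\subseteq\om_1\big\}. \]
This is a family on $\om_1$, because every singleton $B$ is sparse and satisfies $B^\circ=B$. Given $A$, take $B$ from Claim \ref{first} and let $F=B^\circ$. By Claim \ref{second} and the inequality $(1-1/K)^2\geq1-\eps$, the set $F$ is as required. It remains to prove the following.

\begin{claim}
$\mc F$ has no infinite homogeneous set.
\end{claim}
\begin{proof}[Proof of the claim]
Otherwise there are countable ordinals $\al_0<\al_1<\cdots$ and sparse sets $B_k$ such that $\{\al_0,\dots,\al_k\}\subseteq B_k^\circ$ for every $k$.

For a fixed $n$, all the ordinals $r^{B_k}_n(\al_0)$ lie in the finite set $H_n(\al_0)$. By diagonalization there are an infinite $E\subseteq\om$ and ordinals $\ga_n$ such that, for each $n$,
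\[ r^{B_k}_n(\al_0)=\ga_n\quad\text{for all but finitely many }k\in E. \]
Below, ``for large $k$'' means ``for all but finitely many $k\in E$''. By Fact \ref{classes}(c) we have $\ga_0\geq\ga_1\geq\cdots$. So there are $N$ and $\ga\leq\al_0$ such that $\ga_n=\ga$ for all $n\geq N$. In particular, $\ga\in B_k$ for large $k$.

For $i\geq1$ let $m_i$ be the least $m$ with $\ga\in H_m(\al_i)$. It exists by (H2). For a fixed $m$, any finitely many $\al_i$ with $m_i\leq m$ belong to $U^{B_k}_m(\ga)$ for large $k$. Since the sets $B_k$ are sparse, at most $M_m$ indices $i$ satisfy $m_i\leq m$. Hence the set $\{m_i\colon i\geq1\}$ is infinite.

Fix $i\geq 1$ with $m=m_i>N$. For large $k$, the set $B_k$ contains $\al_i$ and, computing in $B_k$,
\[ r_N(\al_0)=r_{m-1}(\al_0)=r_m(\al_0)=\ga. \]
As $\ga$ belongs to both $H_m(\al_i)$ and $H_m(\al_0)$, Fact \ref{classes}(a) gives $r_m(\al_i)=r_m(\ga)=r_m(\al_0)$. As $\ga\notin H_{m-1}(\al_i)$, we have $r_{m-1}(\al_i)\neq\ga$. Therefore
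\[ \al_i\in C_m(\al_0)\setminus C_{m-1}(\al_0), \]
and so $m\in W^{B_k}_N(\al_0)$ for large $k$.

Apply this to $D_N+1$ distinct values $m_i>N$. It follows that $|W^{B_k}_N(\al_0)|>D_N$ for large $k$, which contradicts $\al_0\in B_k^\circ$.
\end{proof}
This completes the proof of the theorem.
\end{proof}

\begin{rem}
The theorem answers both questions from the Introduction: in ZFC there is a $1/2$-filling family on $\om_1$ with no infinite homogeneous set, and so with no uncountable one. The Axiom of Choice was used in Lemma \ref{coherent}. By \cite{AD}, some use of it is unavoidable.
\end{rem}

The control of final segments turns into a statement about weights. Call a finitely supported $x\in\mathbb R^{\om_1}$ \emph{monotone} if $|x_\al|\leq|x_\be|$ whenever $\al<\be$ both belong to the support of $x$.

\begin{cor}\label{monotone}
Let $\mc F$ be as in Theorem \ref{DU}. Then
\[ (1-\eps)\|x\|_1\leq\Phi_{\mc F}(x)\leq\|x\|_1\qquad\text{for every monotone }x. \]
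In particular, $\mc F$ is $(1-\eps)$-filling for every non-decreasing weight on $\om_1$.
\end{cor}
\begin{proof}
The upper estimate is trivial. Let $A=\{\al_1<\dots<\al_p\}$ be the support of $x$, and put $t_0=0$ and $t_i=|x_{\al_i}|$. For the set $F\subseteq A$ given by the theorem we have
\begin{align*}
\sum_{\al\in F}|x_\al|&=\sum_{i=1}^p(t_i-t_{i-1})|F\setminus\al_i|\\
&\geq(1-\eps)\sum_{i=1}^p(t_i-t_{i-1})|A\setminus\al_i|=(1-\eps)\|x\|_1.
\end{align*}
The last assertion follows from \eqref{link}.
\end{proof}

The direction of monotonicity cannot be reversed, even on $\om$: apply Theorem \ref{BFfilling} to $\tau_n=1/(n+1)$.

The error term cannot be improved either. On $\om$, the compact family $\{F\colon|F|\leq(\min F+1)^2\}\cup\{\emptyset\}$ loses at most $\lceil\sqrt{|A|}\,\rceil$ points of each finite $A$. On an uncountable set a linear loss is unavoidable.

\begin{prop}
Let $\mc F$ be a compact family on an uncountable set $\Gamma$. Then there are $\eps>0$ and arbitrarily large finite sets $A\subseteq\Gamma$ such that $|F\cap A|\leq(1-\eps)|A|$ for all $F\in\mc F$.
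\end{prop}
\begin{proof}
Every infinite set has a finite subset outside $\mc F$. Hence a maximal collection of pairwise disjoint finite sets outside $\mc F$ covers all but finitely many points of $\Gamma$. This collection is uncountable, so infinitely many of its members have the same size $k$. Let $\eps=1/k$, and let $A$ be any finite union of such members.
\end{proof}

\section{Applications to summable ideals and Mazur's Lemma}\label{applications}

We can now describe all weights on sets of size at most $\aleph_1$ which are filled by compact families. The answer depends only on the summable ideal.

\begin{thm}\label{weights}
Let $\tau$ be a weight on a set $\Gamma$ with $|\Gamma|\leq\aleph_1$. The following are equivalent:
\begin{enumerate}
\item $\mc I_\tau$ is nowhere tall.
\item For every $\eps\in(0,1)$, some compact family on $\Gamma$ is $(1-\eps)$-filling for $\tau$.
\item For some $c>0$, some compact family on $\Gamma$ is $c$-filling for $\tau$.
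\item There are $c>0$ and a bounded weakly null $(x_\ga)_{\ga\in\Gamma}$ in a Banach space such that $\|\sum_{\ga\in A}\tau_\ga x_\ga\|\geq c\,\mu_\tau(A)$ for every finite $A\subseteq\Gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
(1)$\to$(2): It is enough to find a compact family which is $(1-\eps)^2$-filling for $\tau$. By Fact \ref{nowhere} there is a $\de>0$ such that $S=\{\ga\colon\tau_\ga<\de\}$ has finite measure. In particular, $S$ is countable. Some compact family $\mc F_S$ on $S$ is $(1-\eps)$-filling for $\tau$: use Example \ref{summable} if $S$ is infinite, and take all subsets of $S$ otherwise.

On $L=\Gamma\setminus S$ we split every point into pieces of equal weight. Put $\eta=\eps\de$ and $k_\ga=\lfloor\tau_\ga/\eta\rfloor$ for $\ga\in L$. Then $k_\ga\geq1$ and
\[ (1-\eps)\tau_\ga\leq\eta k_\ga\leq\tau_\ga. \]
The set $L'=\{(\ga,i)\colon\ga\in L,\ i<k_\ga\}$ has size at most $\aleph_1$. By Theorem \ref{DU}, it carries a compact $(1-\eps)$-filling family $\mc G$. Let $\pi\colon L'\to L$ be the projection and let $\mc F_L=\{\pi[G]\colon G\in\mc G\}$. This is a family on $L$.

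Suppose that distinct points $\ga_0,\ga_1,\dots$ form a homogeneous set for $\mc F_L$. Consider the sequences $(i_0,\dots,i_{n-1})$ such that $\{(\ga_j,i_j)\colon j<n\}\in\mc G$. They form an infinite finitely branching tree, and an infinite branch gives an infinite homogeneous set for $\mc G$. This is impossible, so $\mc F_L$ is compact.

If $A\subseteq L$ is finite, choose $G\in\mc G$ such that $G\subseteq\pi^{-1}[A]$ and $|G|\geq(1-\eps)|\pi^{-1}[A]|$. Then
\[ \mu_\tau(\pi[G])\geq\eta|G|\geq(1-\eps)\sum_{\ga\in A}\eta k_\ga\geq(1-\eps)^2\mu_\tau(A). \]
Thus the family $\{F\cup F'\colon F\in\mc F_S,\ F'\in\mc F_L\}$ is $(1-\eps)^2$-filling for $\tau$. It is compact, since an infinite set has infinite intersection with $S$ or with $L$.

\smallskip
(2)$\to$(3): Trivial.

\smallskip
(3)$\to$(4): Take the basis of $X_{\mc F}$, where $\mc F$ is the family from (3), and apply \eqref{link} and Fact \ref{saturated}.

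\smallskip
(4)$\to$(1): If (1) fails, then Fact \ref{nowhere} gives distinct $\ga_n$ with $\tau_{\ga_n}\to0$ and $\sum_n\tau_{\ga_n}=\infty$. Theorem \ref{BFmazur}, applied to the sequence $(x_{\ga_n})$, contradicts (4).
\end{proof}

By Mazur's Lemma, every infinite weakly null set of vectors has convex combinations of arbitrarily small norm, and Theorem \ref{BFmazur} allows one to prescribe the shape of these combinations. The next result shows that arithmetic means do not suffice, even if there are $\aleph_1$ vectors to choose from. Neither do combinations with non-decreasing coefficients.

\begin{cor}\label{banach}
\begin{itemize}
\item[(a)] For every $\eps\in(0,1)$ there is a $c_0$-saturated Banach space with a normalized, weakly null, $1$-unconditional basis $(e_\al)_{\al<\om_1}$ such that $\|\sum_\al x_\al e_\al\|\geq(1-\eps)\|x\|_1$ for every monotone $x$. In particular, for all finite $A\subseteq\om_1$ and all choices of signs,
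\[ \bigg\|\sum_{\al\in A}\pm e_\al\bigg\|\geq(1-\eps)|A|. \]
\item[(b)] There are a reflexive space $Y$, vectors $(y_\al)_{\al<\om_1}$ in its unit ball, and a constant $c>0$ such that $\|\sum_\al x_\al y_\al\|\geq c\|x\|_1$ for every monotone $x$. The vectors $y_\al$ can be chosen to be weakly null.
\end{itemize}
\end{cor}
\begin{proof}
For (a), take $X_{\mc F}$ with $\mc F$ from Theorem \ref{DU}, and apply Fact \ref{saturated} and Corollary \ref{monotone}.

For (b), use (a) with $\eps=1/2$. The set $\{e_\al\colon\al<\om_1\}\cup\{0\}$ is weakly compact, because every weak neighbourhood of $0$ contains all but finitely many of its elements. Let $Y$ and $j$ be given by Theorem \ref{interpolation}. Replacing $Y$ by $Y/\ker j$, we may assume that $j$ is injective. Choose $y_\al$ in the unit ball of $Y$ with $j(y_\al)=e_\al$. For monotone $x$ we get
\[ \|j\|\cdot\bigg\|\sum_\al x_\al y_\al\bigg\|\geq\Phi_{\mc F}(x)\geq\frac12\|x\|_1. \]
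Finally, $j$ is a weak homeomorphism on the weakly compact unit ball of $Y$, so $(y_\al)$ is weakly null.
\end{proof}

\section{Larger cardinals}\label{larger}

Problem DU has also been studied with the Cantor set in place of $\om_1$ (see \cite{DK} and \cite{APR}). This version cannot be decided in ZFC.

\begin{cor}
Assume that a measurable cardinal is consistent. Then the existence of a compact $1/2$-filling family on $2^\om$ is independent of ZFC.
\end{cor}
\begin{proof}
Under CH such a family exists by Theorem \ref{DU}. If the continuum is real-valued measurable, then there is none, by the result from \cite{Fre} quoted in the Introduction.
\end{proof}

Our construction does not go beyond $\om_1$, since (H1) and (H2) force every point to have only countably many predecessors.

\begin{prob}
Is it consistent that there is a compact $1/2$-filling family on $\om_2$?
\end{prob}

An $\om$-Erd\H os cardinal carries no compact filling family $\mc F$. Indeed, it has an infinite subset on which membership in $\mc F$ depends only on cardinality, and such a subset must be homogeneous. By \cite{LT}, this is the only obstruction if we merely ask for arbitrarily large members inside every infinite set. We do not know whether the same can hold for filling families.

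\begin{prob}
Assume $V=L$. Does every infinite cardinal which is smaller than all $\om$-Erd\H os cardinals carry a compact $1/2$-filling family?
\end{prob}

\end{document}
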